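\documentclass[twoside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Mv}{\mathbb{A}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}

\title[On the Stationarity of Limit Laws]{On the Stationarity of Limit Laws in Interacting Particle Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem of Mountford states that every limit law of a finite range particle system on $\ZZ$ is stationary. We use asymptotic coupling to extend it to interactions decaying like $|x-y|^{-\alpha}$. For elliptic rates we reach every $\alpha\ge2$, which is the whole range left open by the known time periodic examples. For arbitrary bounded rates we reach every $\alpha\ge 3$. We also show that the theorem is false on $\ZZ^2$, even for translation invariant systems of range one.
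\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a basic question about continuous time particle systems on $\ZZ^d$. If the law of the system converges along a sequence of times $t_k\to\infty$, must the limit be stationary? For time averaged laws the answer is always yes. For the laws themselves a positive answer is called the \emph{attractor property}. It excludes time periodic behavior, and it turns uniqueness of the stationary measure into convergence from every initial condition.

Mountford \cite{Mou95} proved the attractor property for finite range systems on $\ZZ$ with bounded rates, and Ram\'irez and Varadhan \cite{RV96} gave a proof by relative entropy. Two questions have remained. The first is how far the interaction may reach. Jahnel and K\"oppl \cite{JK26} have treated exponentially decaying interactions. For power laws, the positive results that we know of require more structure, such as reversibility \cite{JK25}. In the other direction, K\"oppl and Jahnel \cite{KJ25} built systems on $\ZZ$ with periodic orbits by discretizing the XY chain with couplings $|x-y|^{-\alpha}$, $1<\alpha<2$. The second question is whether the theorem holds on $\ZZ^2$. It does for reversible dynamics, by a line of argument going back to \cite{HS77} (see \cite{JK25}). Kinetic roughening also suggests that planar short range systems cannot keep a coherent phase \cite{GMSB93}. The rigorous counterexamples known to us either live in dimension at least three \cite{MS11,JK14} or have long range interactions \cite{KJ25}.

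Our approach comes from the asymptotic coupling method for stochastic PDEs, as presented by Glatt-Holtz, Mattingly and Richards \cite{GMR17}, following \cite{HMS11}. There one solution is steered onto another by a control which acts only on finitely many determining modes and has bounded Girsanov cost. The cost need not be small, and the steering may fail with positive probability, because two ergodic measures are either equal or singular. We steer a particle system onto its own time shift. Extreme entrance laws take the place of ergodic measures, the sites of a backward space-time cone take the place of the determining modes, and the control consists of additional clock rings. The idea of producing a time shift by a slight acceleration is due to \cite{Mou95,RV96}. The freedom to work with a cost that is merely bounded is what allows us to include the endpoint exponents.

Our first example is an arbitrary system on $\ZZ$ with bounded rates, in which the influence of site $y$ on the rates at $x$ is $O(|x-y|^{-\alpha})$. We prove the attractor property for all $\alpha\ge3$ (Proposition~\ref{prop:general}). The rates may vanish, moves may involve several neighboring sites, and translation invariance is not assumed.

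The second example is our main application. For single site dynamics whose allowed transitions have rates bounded below, we prove the attractor property for all $\alpha\ge 2$ (Proposition~\ref{prop:elliptic}). When $2\le\alpha<3$, discrepancies between two coupled copies can travel faster than any linear speed, and the usual localization is lost. We show that relative entropy still travels at a linear speed, up to a logarithm at $\alpha=2$. This estimate replaces the contraction of the uncontrolled modes in \cite{GMR17}.

The last example answers the second question in the negative. We construct a translation invariant system of range one on $\ZZ^2$, and an initial configuration, with a limit law that is not stationary (Proposition~\ref{prop:plane}). The system contains arbitrarily long timers with bounded error, made of exclusion processes joined by majority gates. Hence the restriction of our coupling argument to one dimension cannot be removed.

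Some related questions are not settled here. The planar example has rates that vanish, and we do not claim that it has a periodic orbit. On $\ZZ$ we do not treat non-elliptic rates with $2\le\alpha<3$.

Section~\ref{sec:frame} gives the abstract criterion, the forms of Girsanov's theorem that we need, and the choice of control. The three examples occupy Section~\ref{sec:examples}. The appendix contains a lemma on medians used in the planar construction.

\section{An Abstract Framework for Stationary Limits}
\label{sec:frame}

\subsection{Generalities}
\label{sec:gen}

Let $S$ be a finite set and $X=S^{\ZZ^d}$. We write $|x|$ for the supremum norm and $\Lambda_n=\{x\in\ZZ^d:|x|\le n\}$. Fix an integer $R\ge0$ and put $\Mv=S^{\Lambda_R}$. For $a\in\Mv$, let $\eta^{x,a}$ be the configuration obtained from $\eta$ by writing the pattern $a$ on $x+\Lambda_R$. We consider generators
\[
 Lf(\eta)=\sum_{x\in\ZZ^d}\sum_{a\in\Mv}c_x(\eta,a)\big(f(\eta^{x,a})-f(\eta)\big),
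\]
where each $c_x(\cdot,a)$ is continuous with values in a fixed interval $[0,B]$. The influence of $y$ on $x$ is
\[
 \gamma(x,y)=\sup\{|c_x(\eta,a)-c_x(\zeta,a)| : a\in\Mv,\ \eta=\zeta\text{ off }y\}.
\]
We always assume the usual condition
\begin{equation}\label{eq:liggett}
 \sup_x\sum_y\gamma(x,y)<\infty ,
\end{equation}
under which $L$ generates a Feller semigroup $(P_t)$; see \cite[Chapter I]{Lig85}. Our decay hypotheses are expressed through
\[
 \omega(r)=\sup\{|c_x(\eta,a)-c_x(\zeta,a)| : x\in\ZZ^d,\ a\in\Mv,\ \eta_y=\zeta_y\text{ whenever }|y-x|\le r\}.
\]
If $d=1$ and $\gamma(x,y)\le C|x-y|^{-\alpha}$ for $x\neq y$, with $\alpha>1$, then \eqref{eq:liggett} holds and $\omega(r)\le C'(1+r)^{1-\alpha}$.

The process can be driven by a Poisson process $N$ of unit intensity on $\ZZ^d\times\Mv\times[0,\infty)\times[0,B]$. A point $(x,a,s,z)$ of $N$ triggers the move $(x,a)$ at time $s$ when $z\le c_x(\eta_{s-},a)$. By \eqref{eq:liggett}, Picard iteration converges in the distance $\sup_x\Prb(\text{the paths differ at $x$ before time }t)$. It yields a unique adapted solution, which is a measurable function of $\eta_0$ and $N$; compare \cite{GK06}. The same is true when $N$ has any bounded deterministic intensity. If the intensity is $1+\lambda(s)$ at time $s$, the solution is a time change of the original process, and its law at time $T$ is $\mu P_{T+\tau}$. Here $\mu$ is the initial law and $\tau=\int_0^T\lambda\,ds$.

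We use the attractor property in the following uniform form:
\begin{equation}\label{eq:A}
 \lim_{t\to\infty}\|P_{t+\tau}f-P_tf\|_\infty=0\qquad\text{for all }f\in C(X),\ \tau>0 .
\end{equation}
Under \eqref{eq:A}, every weak limit of $\mu_kP_{t_k}$ with $t_k\to\infty$ is stationary, whatever the laws $\mu_k$. In particular every periodic orbit of laws is constant. If moreover there is only one stationary measure $\pi$, compactness gives $P_tf\to\int f\,d\pi$ uniformly.

For probability measures we put $\|\mu-\nu\|=\sup_E|\mu(E)-\nu(E)|$, so that $\mu\wedge\nu$ has mass $1-\|\mu-\nu\|$. The same distance between the marginals on $\Lambda$ is denoted by $\|\mu-\nu\|_\Lambda$, and $\Ent(\cdot\,|\,\cdot)$ is relative entropy.

\subsection{Equivalent Couplings and Entrance Laws}

An \emph{entrance law} is a family $\nu=(\nu_t)_{t\in\RR}$ of probability measures on $X$ such that $\nu_sP_{t-s}=\nu_t$ for $s\le t$. By the Feller property, the entrance laws form a compact convex set for the topology of weak convergence at each time.

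\begin{theorem}\label{thm:abstract}
Suppose that for each $\tau\in(0,1]$ there is $p>0$ with the following property. For arbitrarily large $n$ there is $T\ge0$ such that
\begin{equation}\label{eq:overlap}
 \|\mu P_{T+\tau}-\mu P_T\|_{\Lambda_n}\le1-p\qquad\text{for every initial law }\mu .
\end{equation}
Then \eqref{eq:A} holds.
\end{theorem}

\begin{remark}
This is a counterpart of the uniqueness criterion of \cite[Section 2.2]{GMR17}. It is also a local version of the zero-two law \cite{OS70}, and the proof rests on the classical fact that distinct extreme entrance laws are singular \cite{Dyn78}. It is essential that $p$ does not depend on $n$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Let $\nu$ be an extreme entrance law, fix $\tau\in(0,1]$, and set $\nu'_t=\nu_{t+\tau}$. Then $\nu'$ is also extreme. Apply \eqref{eq:overlap} with $\mu=\nu_{t-T}$ and let $n\to\infty$. This shows that $\nu_t\wedge\nu_t'$ has mass at least $p$ for every $t$.

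For $s\le t$ put $\kappa_t^s=(\nu_s\wedge\nu_s')P_{t-s}$. If $r\le s$ then $(\nu_r\wedge\nu_r')P_{s-r}\le\nu_s\wedge\nu_s'$, so $\kappa^r_t\le\kappa^s_t$. As $s\to-\infty$ these measures therefore decrease, in total variation, to a measure $\kappa_t$. The limits satisfy
\[
 \kappa_sP_{t-s}=\kappa_t,\qquad \kappa_t\le\nu_t\wedge\nu_t',
\]
and they have a common mass $q\ge p$. If $q=1$ then $\nu=\kappa=\nu'$. Otherwise $\nu$ is a convex combination of the entrance laws $\kappa/q$ and $(\nu-\kappa)/(1-q)$. Extremality gives $\nu=\kappa/q$, and in the same way $\nu'=\kappa/q$. Thus $\nu=\nu'$ for every $\tau\in(0,1]$, and $\nu$ is constant. By the Krein--Milman theorem every entrance law is constant.

If \eqref{eq:A} failed, there would be $f$, $\tau$, configurations $\eta_k$ and times $t_k\to\infty$ for which $|P_{t_k+\tau}f(\eta_k)-P_{t_k}f(\eta_k)|$ stays away from zero. Along a subsequence, $\delta_{\eta_k}P_{t_k-i}$ converges to some $\nu_{-i}$ for every integer $i\ge0$. By the Feller property, $\nu_t=\nu_{-i}P_{t+i}$ defines an entrance law. It satisfies $\nu_\tau\neq\nu_0$, a contradiction.
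\end{proof}

In the examples we verify \eqref{eq:overlap} with an auxiliary copy of the system. It must agree with the shifted process with reasonable probability, and it must have bounded entropy with respect to the unshifted one.

\begin{corollary}\label{cor:use}
Suppose that there is $H<\infty$ with the following property. For every $\tau\in(0,1]$ and all large $n$ there is $T$ such that, for every $\mu$, some probability measure $\tilde\mu$ on $S^{\Lambda_n}$ satisfies
\begin{equation}\label{eq:use}
 \|\tilde\mu-\mu P_{T+\tau}\|_{\Lambda_n}\le\tfrac14,\qquad \Ent\big(\tilde\mu\,\big|\,(\mu P_T)|_{\Lambda_n}\big)\le H .
\end{equation}
Then \eqref{eq:A} holds.
\end{corollary}

\begin{proof}
Let $\mu_0,\mu_1$ be the marginals of $\mu P_T,\mu P_{T+\tau}$ on $\Lambda_n$, and let $E$ be the set of patterns to which $\mu_1$ gives more mass than $\mu_0$. The mass of $\mu_0\wedge\mu_1$ is $\mu_0(E)+\mu_1(E^c)$. If $\mu_1(E^c)<1/4$ then $\tilde\mu(E)\ge1/2$. The entropy inequality $\tilde\mu(E)\log(1/\mu_0(E))\le H+\log2$ then gives $\mu_0(E)\ge e^{-2H}/4$. In either case \eqref{eq:overlap} holds with $p=e^{-2H}/4$.
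\end{proof}

\subsection{Girsanov's Theorem for Jump Processes}

Set $\Psi(q',q)=q'\log(q'/q)-q'+q$, with $\Psi(0,0)=0$. Note that $\Psi(q',q)\le(q'-q)^2/q$ for $q>0$. We need two standard consequences of the likelihood ratio formula for point processes \cite{Jac75}.

\begin{theorem}\label{thm:girsanov}
\emph{(i)} Let $N$ and $\tilde N$ be Poisson processes with intensity measures $\vartheta$ and $(1+h)\vartheta$, where $h\ge0$ is bounded and vanishes outside a set of finite measure. Their laws are equivalent, and the entropy of the second with respect to the first is $\int\Psi(1+h,1)\,d\vartheta\le\int h^2d\vartheta$.

\emph{(ii)} Let $Q,Q'$ be two laws for a jump process on a finite set, with the same initial distribution. Suppose that, in the natural filtration, the finitely many jump types $e$ have bounded predictable intensities $q_e$ under $Q$ and $q'_e$ under $Q'$. Suppose also that $q_e$ and $q_e'$ vanish together and are otherwise bounded below by a positive constant. Then the laws on $[0,t]$ are equivalent, and the entropy of $Q'$ with respect to $Q$ on this interval is
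\[
 \E_{Q'}\int_0^t\sum_e\Psi\big(q'_e(s),q_e(s)\big)\,ds .
\]
\end{theorem}

\subsection{A Recipe for the Control}
\label{sec:recipe}

Running all clocks at speed $1+\lambda(s)$, with $\int_0^T\lambda=\tau$, produces the law $\mu P_{T+\tau}$ exactly. On the infinite lattice this has infinite cost. Suppose, however, that about $w(u)$ sites at time $T-u$ determine the state of $\Lambda_n$ at time $T$. Accelerating these sites alone costs about $\int_0^T\lambda(s)^2w(T-s)\,ds$, which is smallest when $\lambda(s)$ is proportional to $1/w(T-s)$.

One choice will serve in both one-dimensional examples. For $n\ge3$ and $\tau\in(0,1]$ let
\begin{equation}\label{eq:control}
 T=n^2,\qquad w(u)=n+u\log n,\qquad I=\int_0^T\frac{du}{w(u)},\qquad \lambda(s)=\frac{\tau}{I\,w(T-s)} .
\end{equation}
Since $I=\log(1+n\log n)/\log n$ lies in $[1,2]$, we have
\begin{equation}\label{eq:cost}
 0\le\lambda\le1,\qquad \int_0^T\lambda(s)\,ds=\tau,\qquad \int_0^T\lambda(s)^2w(T-s)\,ds=\frac{\tau^2}{I}\le1 .
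\end{equation}
The factor $\log n$ in the slope of the cone is needed at the endpoint exponents. With it the cost does not tend to zero as $n\to\infty$, but Corollary~\ref{cor:use} does not ask for that. What remains is to show that the sites outside the cone can be left uncontrolled.

\section{Examples}
\label{sec:examples}

Below, $C$ denotes a constant which may change from line to line. It never depends on $n$, $\tau$ or $\mu$.

\subsection{Long Range Chains with Arbitrary Rates}
\label{sec:general}

We first take $d=1$ and assume, besides \eqref{eq:liggett}, only that
\begin{equation}\label{eq:alpha3}
 \omega(r)\le C(1+r)^{-2}.
\end{equation}

\subsubsection{The Controlled System}

Fix a constant $V\ge4$, to be chosen below, and let $n\ge\max(V,R)$. Take $T,w,\lambda$ from \eqref{eq:control}. Let $N$ be the noise of Section~\ref{sec:gen}, and let $N^+$ be an independent Poisson process on the same space with intensity $\lambda(s)$, $s\le T$. Define
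\[
 N'=N+N^+,\qquad \tilde N=N+N^+\big|_{\{|x|\le Vw(T-s)\}} .
\]
Let $\eta'$ and $\tilde\eta$ be the solutions driven by $N'$ and $\tilde N$, from a common initial configuration with law $\mu$. Then $\eta_T'$ has law $\mu P_{T+\tau}$. At time $s$ at most $3Vw(T-s)$ sites are controlled. Since entropy decreases under measurable maps, Theorem~\ref{thm:girsanov}(i) and \eqref{eq:cost} give
\begin{equation}\label{eq:ent:general}
 \Ent\big(\operatorname{Law}(\tilde\eta_T)\,\big|\,\mu P_T\big)\le3V|\Mv|B .
\end{equation}

\subsubsection{Asymptotic Coupling Arguments}

We construct a nonincreasing radius $\rho_s\le Vw(T-s)-R$ such that $\eta_s'=\tilde\eta_s$ on $[-\rho_s,\rho_s]$. It starts from $\rho_0=Vw(T)-R$, and between jumps it decreases only as required by the upper bound. Only points $(x,a,s,z)$ with $|x|\le\rho_{s-}+R$ can affect the interval, and such points belong to both noises or to neither. If one of them triggers a move in both copies, or in neither, agreement is preserved. If it triggers a move in exactly one copy, we let $\rho$ jump down to $|x|-R-1$. The size of this jump is $\rho_{s-}-|x|+R+1\ge1$.

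At a site with $|x|\le\rho_{s-}$, such points arrive with intensity at most $2|\Mv|\,\omega(\rho_{s-}-|x|)$. At each of the boundedly many remaining sites the intensity is at most $2|\Mv|B$. By \eqref{eq:alpha3} there is $C_1$, independent of $V$ and $n$, such that
\begin{equation}\label{eq:tail}
 \text{jumps of size at least $r$ have intensity at most }C_1/r,\qquad r\ge1 .
\end{equation}
If $D(u)$ is the sum of the jump sizes during $(T-u,T]$, then by construction
\begin{equation}\label{eq:rho}
 \rho_T\ge\inf_{0\le u\le T}\big(Vw(u)-R-D(u)\big).
\end{equation}

Call a jump at time $T-u$ \emph{large} if its size exceeds $Vw(u)$. By \eqref{eq:tail}, the probability that there is a large jump is at most $C_1I/V\le2C_1/V$. Let $D'(u)$ be the contribution of the other jumps to $D(u)$. Since $Vw(T)\le n^4$, \eqref{eq:tail} bounds the compensator of $D'(u)$ by
\[
 C_1u\big(1+\log(Vw(T))\big)\le5C_1u\log n\le5C_1w(u).
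\]
It bounds the second moment of the compensated sum by $2C_1uVw(u)\le2C_1Vw(u)^2/\log n$. For $V\ge60C_1$, Chebyshev's inequality gives
\begin{equation}\label{eq:cheb}
 \Prb\Big(D'(u)>\frac{Vw(u)}6\Big)\le\frac{288\,C_1}{V\log n}.
\end{equation}

Let $u_0=0$ and $u_k=\min(2^kn/\log n,\,T)$ for $k\ge1$. This sequence reaches $T$ in at most $4\log n$ steps, and $w(u_k)\le3w(u_{k-1})$. Apply \eqref{eq:cheb} at each $u_k$ and use that $D$ is nondecreasing. Outside an event of probability at most $1154\,C_1/V$, we obtain $D(u)\le Vw(u)/2$ for all $u\le T$. We now fix $V$ so that this probability is at most $1/4$. By \eqref{eq:rho}, with probability at least $3/4$,
\[
 \rho_T\ge Vn/2-R\ge n,\qquad\text{and hence}\qquad \eta'_T=\tilde\eta_T\ \text{ on }\Lambda_n .
\]
Together with \eqref{eq:ent:general}, this verifies \eqref{eq:use} for the law of $\tilde\eta_T$ on $\Lambda_n$. Corollary~\ref{cor:use} yields the following.

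\begin{proposition}\label{prop:general}
Every system on $\ZZ$ satisfying \eqref{eq:liggett} and \eqref{eq:alpha3} has the attractor property \eqref{eq:A}. In particular this holds whenever the rates are bounded and $\gamma(x,y)\le C|x-y|^{-\alpha}$ with $\alpha\ge3$.
\end{proposition}

\subsection{Elliptic Chains up to the Inverse Square Law}
\label{sec:elliptic}

We now take $d=1$ and $R=0$, and weaken \eqref{eq:alpha3} to
\begin{equation}\label{eq:alpha2}
 \omega(r)\le C(1+r)^{-1}.
\end{equation}
In exchange we ask that the system be \emph{elliptic}. This means that there is $c_0>0$ such that, for every $x$ and all distinct $a,a'\in S$, the restriction of $c_x(\cdot,a)$ to $\{\eta_x=a'\}$ is either identically zero or bounded below by $c_0$. Uniformly positive rates are elliptic. So are driven clock models, in which a spin may only advance around a cycle, provided that it does so at a rate bounded below.

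The pathwise argument above no longer applies, since the jumps of $\rho$ may have tails of order $r^{2-\alpha}$. Ellipticity helps because a small change $\varepsilon$ in a rate costs only $\varepsilon^2$ in entropy, although it produces discrepancies at rate $\varepsilon$. We therefore accelerate every site, and estimate the part of the cost that is visible in a finite window.

\subsubsection{Mathematical Preliminaries}

Take $T,w,\lambda$ from \eqref{eq:control}. Let $Q$ be the law on $[0,T]$ of the process started from $\mu$. Let $Q'$ be the law of the process with the same initial distribution and rates $(1+\lambda(s))c_x$. For $k\ge0$ set
\[
 \FF^k_s=\sigma\big(\eta_r(x):r\le s,\ |x|\le k\big),\qquad H_k(s)=\Ent\big(Q'|_{\FF_s^k}\,\big|\,Q|_{\FF_s^k}\big).
\]
The restriction of the process to $\Lambda_k$ is a jump process on a finite set. In its natural filtration, the jump of $\eta_x$ to $a$ has intensity $\hat c_{x,a}$ under $Q$ and $(1+\lambda)\hat c'_{x,a}$ under $Q'$. Here $\hat c_{x,a}$ and $\hat c'_{x,a}$ are the predictable projections of $c_x(\eta_{s-},a)$, so that for almost every $s$
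\[
 \hat c_{x,a}(s)=\E_Q\big[c_x(\eta_s,a)\,\big|\,\FF_s^k\big],\qquad
 \hat c'_{x,a}(s)=\E_{Q'}\big[c_x(\eta_s,a)\,\big|\,\FF_s^k\big].
\]
Whether this jump is allowed depends only on $\eta_{s-}(x)$, which is observed. We may thus choose versions of the two projections which vanish together and otherwise lie in $[c_0,B]$. Theorem~\ref{thm:girsanov}(ii) shows that $Q$ and $Q'$ are equivalent on each $\FF^k_T$, that $H_k(0)=0$, and that $0\le \dot H_k\le C(k+1)$. It also gives, for almost every $s$,
\begin{equation}\label{eq:dH}
 \dot H_k(s)\le C\lambda(s)^2(k+1)+C\sum_{|x|\le k}\sum_a\E_{Q'}\big|\hat c'_{x,a}(s)-\hat c_{x,a}(s)\big|^2 .
\end{equation}

\subsubsection{The Propagation of Entropy}

The last term in \eqref{eq:dH} is the entropy that enters the window from outside. Entropy fluxes through a boundary were used for reversible systems in \cite{HS77}. Here we bound the flux by the entropy present in larger windows.

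\begin{lemma}\label{lem:flux}
There is $C_2$ such that, for all integers $k,J\ge0$ and almost every $s\in[0,T]$,
\begin{equation}\label{eq:flux}
 \dot H_k(s)\le C_2\Big(\lambda(s)^2(k+1)+2^{-J}+\sum_{j=0}^J2^{-j}\big(H_{k+2^j}(s)-H_k(s)\big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $s$ and write $\Delta_j=H_{k+2^j}(s)-H_k(s)\ge0$. By the chain rule, $\Delta_j$ is the $Q'$-expectation of the relative entropy between the conditional laws of $Q'$ and $Q$ on $\FF_s^{k+2^j}$, given $\FF_s^k$. Apply Pinsker's inequality to these conditional laws. For every bounded $\FF_s^{k+2^j}$-measurable $g$ we get
\begin{equation}\label{eq:pinsker}
 \big\|\E_{Q'}[g\,|\,\FF_s^k]-\E_Q[g\,|\,\FF_s^k]\big\|_{L^2(Q')}\le\|g\|_\infty\sqrt{2\Delta_j}.
\end{equation}

Fix $x\in\Lambda_k$ and $a$, and put $\delta=k-|x|$. Choose a reference configuration. For $0\le j\le J$, let $c^{(j)}$ be the value of $c_x(\cdot,a)$ at the configuration equal to $\eta_s$ on $\Lambda_{k+2^j}$ and to the reference configuration elsewhere. Define $c^{(-1)}$ in the same way using $\Lambda_k$. By \eqref{eq:alpha2},
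\[
 |c^{(j)}-c^{(j-1)}|\le\frac{C}{\delta+2^j}\quad(0\le j\le J),\qquad |c_x(\eta_s,a)-c^{(J)}|\le\frac C{\delta+2^J}.
\]
The variable $c^{(-1)}$ is $\FF_s^k$-measurable, so it does not contribute to $\hat c'_{x,a}-\hat c_{x,a}$. Applying \eqref{eq:pinsker} to each increment $c^{(j)}-c^{(j-1)}$, we find
\begin{equation}\label{eq:site}
 \|\hat c'_{x,a}(s)-\hat c_{x,a}(s)\|_{L^2(Q')}\le C\sum_{j=0}^J\frac{\sqrt{\Delta_j}}{\delta+2^j}+\frac C{\delta+2^J}.
\end{equation}

We square \eqref{eq:site} and sum over $x$. Each value of $\delta$ occurs at most twice, and
\[
 \sum_{\delta\ge0}\frac1{(\delta+2^i)(\delta+2^j)}\le C\,\frac{1+|i-j|}{2^{\max(i,j)}}
 =C\,(1+|i-j|)\,2^{-|i-j|/2}\,2^{-i/2}\,2^{-j/2}.
\]
With $b_j=(2^{-j}\Delta_j)^{1/2}$, the double sum in \eqref{eq:dH} is therefore at most
\[
 C\sum_{i,j=0}^J(1+|i-j|)2^{-|i-j|/2}\,b_ib_j+C2^{-J}\le C\sum_{j=0}^Jb_j^2+C2^{-J}.
\]
The last step uses $2b_ib_j\le b_i^2+b_j^2$ and the summability of the kernel. This proves \eqref{eq:flux}.
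\end{proof}

\subsubsection{Asymptotic Coupling Arguments}

The last term of \eqref{eq:flux} is the generator of a random walk acting on the index $k$. Choose $J$ with $n^2\le2^J<2n^2$. Let $(K_u)_{u\ge0}$ be the walk which starts at $n$ and, for each $0\le j\le J$, jumps up by $2^j$ at rate $C_22^{-j}$. Then
\[
 \E K_u=n+C_2(J+1)u\le Cw(u).
\]
Thus $K$ plays the role of the cone of determining sites.

Consider $G(s)=\E\big[H_{K_{T-s}}(s)\big]$, which satisfies $G(0)=0$ and $G(T)=H_n(T)$. Since $H_k$ and $\dot H_k$ grow at most linearly in $k$, and $K$ has bounded jumps and rates, $G$ is absolutely continuous and may be differentiated term by term. The generator of $K$ cancels the last term of \eqref{eq:flux}, leaving
\[
 \dot G(s)\le C_2\big(\lambda(s)^2\,\E[K_{T-s}+1]+2^{-J}\big).
\]
Integrating and using \eqref{eq:cost},
\[
 H_n(T)\le C\int_0^T\lambda(s)^2w(T-s)\,ds+C_2T2^{-J}\le C .
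\]
The laws of $\eta_T$ under $Q'$ and $Q$ are $\mu P_{T+\tau}$ and $\mu P_T$. Hence \eqref{eq:use} holds with $\tilde\mu$ equal to the marginal of $\mu P_{T+\tau}$ itself. By Corollary~\ref{cor:use} we arrive at our main one-dimensional result.

\begin{proposition}\label{prop:elliptic}
Every elliptic single site system on $\ZZ$ satisfying \eqref{eq:liggett} and \eqref{eq:alpha2} has the attractor property \eqref{eq:A}. In particular this holds for bounded elliptic rates with $\gamma(x,y)\le C|x-y|^{-\alpha}$ and $\alpha\ge2$. Such a system has no non-constant periodic orbit of laws. If its stationary measure is unique, the system converges to it uniformly in the initial condition.
\end{proposition}

\subsection{A Planar System with a Non-Stationary Limit}
\label{sec:plane}

In the plane a cone has sections of size about $(n+u)^2$, and the optimal cost in Section~\ref{sec:recipe} grows with $n$. We now show that this reflects a real obstruction. We build a system in which a signal, launched arbitrarily far away at time zero, reaches a fixed site at a time whose variance is bounded.

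Signals travel along wires and are combined by majority gates, in the spirit of \cite{vN56}. If each wire were a simple chain of relays, its delay would have variance proportional to its length. The plane does not hold enough wires to average this out; compare the divergence of fluctuations in planar first passage percolation \cite{PP94,NP95}. We instead send a whole train of exclusion particles along each wire, which makes the variance sublinear.

\subsubsection{The Mathematical Setting}

A \emph{wire of size $m$} is a ring of cells $1,\dots,4m$ carrying $m$ particles, one of which is marked, together with two bits $g$ and $o$. It receives a time dependent input bit. Each bond $(q,q+1)$ has a rate one Poisson clock. When the clock rings, a particle in cell $q$ moves to cell $q+1$ if that cell is empty. The bond $(4m,1)$ is a \emph{gate}, and can be crossed only while the input differs from $g$. The bit $g$ flips whenever the marked particle crosses the gate. The \emph{output} $o$ flips whenever the marked particle crosses the bond $(2m,2m+1)$. The wire is \emph{at rest with value $v$} if $g=o=v$ and the particles fill the cells $3m+1,\dots,4m$, with the marked one in cell $3m+1$. It stays at rest as long as its input is $v$.

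Fix an odd integer $b\ge7$, to be chosen below. For $k\ge0$ and $0\le i<b^k$ we take a wire $(k,i)$ of size $m_k=b^{k+1}-b^k$, and call $k$ its \emph{level}. Its input is the majority of the outputs of the $b$ wires $(k+1,i')$ with $\lfloor i'/b\rfloor=i$. All clocks are independent. The wire $(0,0)$ is the \emph{root}.

We check that, for given initial data, this network is a particle system of the required kind. For $1\le q\le2m_k$, place the cells $q$ and $4m_k+1-q$ of the wire $(k,i)$ at the site
\[
 \Big(2b^{k+1}+1-q,\ \big\lfloor(1-\theta)i+\theta\lfloor i/b\rfloor\big\rfloor\Big),\qquad \theta=\frac{q-1}{2m_k-1}.
\]
Since $i<b^k\le2m_k-1$, consecutive cells are at distance at most one. The gate of $(k,i)$ lies at $(2b^{k+1},i)$, and the output bonds of the wires feeding it lie at the adjacent site $(2b^{k+1}+1,i)$. Different levels occupy different columns. Within a level, the quantity $(1-\theta)i+\theta\lfloor i/b\rfloor$ is nondecreasing in $i$ and grows by at least one when $i$ grows by $b$. So at most $b$ wires pass through any site.

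For each bond, store two bits at the site of its first cell. They are the parity of the number of crossings of the bond, and the parity of the number of crossings by the marked particle. Given the initial data, the content of a cell is determined by the bits of its two bonds, and $g$ and $o$ are determined by the bits of the gate and of the output bond. Each move then changes the state of one site, at a rate in $\{0,1\}$ determined by the states within distance one. A site holds at most $4b$ bits, so only finitely many local update rules are possible. We adjoin the name of its rule to the state of each site, as a component that never changes. The result is a translation invariant single site system of range one on $\ZZ^2$, with a finite spin space which depends only on $b$. The output of the root is a function of one spin.

\subsubsection{Timing Estimates}

Suppose that a wire of size $m$ is at rest with value $v$. Suppose that its input switches to $1-v$ at a time $t_0$ independent of its clocks, and then stays there. The gate is open until the marked particle, which is last in the train, has crossed it. Each particle thus crosses the gate exactly once. The output flips exactly once, and after an almost surely finite time the wire is at rest with value $1-v$.

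The output flips at the $3m$-th jump of the marked particle. During its first $3m$ jumps the leading particle meets no obstacle. So, for $\ell\le m$ and $q\le3m$, the time $t(\ell,q)$ of the $q$-th jump of the $\ell$-th particle obeys the last passage recursion
\[
 t(\ell,q)=\max\{t(\ell-1,q),\,t(\ell,q-1)\}+\xi_{\ell,q},\qquad t(0,\cdot)=t(\cdot,0)=t_0,
\]
with independent standard exponentials $\xi_{\ell,q}$. The output therefore flips at time $t_0+G_m$, where $G_m$ is independent of $t_0$ and has the law of the exponential last passage time of an $m\times3m$ rectangle.

We use two known facts about $G_m$. By \cite[Proposition 1.4]{Joh00}, it has the law of $x_m$ under the probability density proportional to
\begin{equation}\label{eq:laguerre}
 \prod_{i<j}(x_j-x_i)^2\prod_{i=1}^mx_i^{2m}e^{-x_i}\qquad\text{on }\{0<x_1<\dots<x_m\}.
\end{equation}
By the variance bound for Laguerre ensembles in \cite[Corollary 3]{LR10}, there is a universal constant $C_3$ with
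\begin{equation}\label{eq:var}
 \Var G_m\le C_3\,m^{2/3}.
\end{equation}
The density \eqref{eq:laguerre} is log-concave. Marginals and convolutions of log-concave densities are log-concave \cite{Pre73}, so $G_m$ has a log-concave density.

Now define the \emph{reference system} of depth $n$ and value $v$. It consists of the wires of level at most $n$, all initially at rest with value $v$, with the inputs of level $n$ held at $1-v$. By downward induction on the level, every output flips exactly once, and the system eventually comes to rest with value $1-v$. Let $Y_k$ be the flipping time of an output of level $k$. Different subtrees use different clocks, so
\[
 Y_n\overset{d}{=}G_{m_n},\qquad Y_k\overset{d}{=}\operatorname{median}\big(Y_{k+1}^{(1)},\dots,Y_{k+1}^{(b)}\big)+G_{m_k},
\]
where the $Y^{(i)}_{k+1}$ are copies of $Y_{k+1}$ and all variables on the right are independent. By Lemma~\ref{lem:median} in the appendix and \eqref{eq:var}, every $Y_k$ has a log-concave density, and
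\[
 \Var Y_k\le\frac{C_4}b\Var Y_{k+1}+C_3\,b^{2(k+1)/3},
\]
with $C_4$ universal. We fix $b$ so large that $C_4b^{-1/3}\le1/2$. Then
\begin{equation}\label{eq:timer}
 \Var Y_0\le C_3b^{2/3}\sum_{k\ge0}\big(C_4b^{-1/3}\big)^k\le2C_3b^{2/3}=:\sigma^2,
\end{equation}
whatever the depth $n$. On the other hand $\E Y_0\ge3m_n$, which tends to infinity.

\subsubsection{The Initial Configuration}

It remains to launch infinitely many signals from a single configuration. Let $v_j=j\bmod2$ and $\varepsilon_j=2^{-j}/32$. Starting from $n_0=-1$ and $T_0=0$, we choose levels $n_j$ and times $T_j$ inductively. Let $\mathcal S_j$ be the reference system of depth $n_j$ and value $v_j$, driven by the clocks of the full network. Let $Z_j$ be the flipping time of its root, and $t_j=\E Z_j$.

To flip the output of a wire of size $m$ that starts at rest, the marked particle must cross $3m$ given bonds in order. Let $E_j$ be the event that there is no wire of level $n_j$ in which the clocks of these bonds ring in that order during $[0,T_{j-1}]$. On $E_j$ no output of level $n_j$ changes up to time $T_{j-1}$, regardless of the inputs. Moreover
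\[
 \Prb(E_j^c)\le b^{n_j}\,\frac{T_{j-1}^{3m_{n_j}}}{(3m_{n_j})!}.
\]
We may therefore choose $n_j>n_{j-1}$ so that $\Prb(E_j^c)\le\varepsilon_j$ and $t_j\ge T_{j-1}+4\sigma$. Next, let $F_j$ be the event that $\mathcal S_j$ is at rest with value $v_{j+1}$ at time $T_j$. We choose $T_j\ge t_j+4\sigma$ so that $\Prb(F_j^c)\le\varepsilon_j$. The event $\Omega_0=\bigcap_{j\ge1}(E_j\cap F_j)$ has probability at least $15/16$.

Let $\eta^*$ be the configuration in which, for every $j\ge1$, the wires with level in $(n_{j-1},n_j]$ are at rest with value $v_j$. We claim that on $\Omega_0$, for every $j\ge1$, the levels at most $n_j$ of the network started from $\eta^*$ coincide with $\mathcal S_j$ during $[T_{j-1},T_j]$.

Indeed, by $E_{j+1}$ the outputs of level $n_{j+1}$ equal $v_{j+1}$ up to time $T_j$, so the levels in $(n_j,n_{j+1})$ stay at rest. The inputs of level $n_j$ thus equal $v_{j+1}$ on $[0,T_j]$, and this level evolves as it does in $\mathcal S_j$. It suffices to check that the lower levels of the two systems agree at time $T_{j-1}$. In $\mathcal S_j$ they are then at rest with value $v_j$, by $E_j$. In the full network the same is true of the levels in $(n_{j-1},n_j)$, again by $E_j$. For $j\ge2$ it is true of the levels at most $n_{j-1}$ by $F_{j-1}$ and the claim for $j-1$. This proves the claim by induction.

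By \eqref{eq:timer}, $\Prb(|Z_j-t_j|\ge4\sigma)\le1/16$. Hence, with probability at least $7/8$, the output of the root is $v_j$ at time $t_j-4\sigma$ and $1-v_j$ at time $t_j+4\sigma$. Let $\nu$ be any weak limit point of $\delta_{\eta^*}P_{t_j-4\sigma}$ along even $j$, and let $f$ be the output of the root. By the Feller property,
\[
 \int f\,d\nu\le\frac18,\qquad \int P_{8\sigma}f\,d\nu\ge\frac78 .
\]
So $\nu$ is not stationary, and we have established the following.

\begin{proposition}\label{prop:plane}
There is a translation invariant single site system on $\ZZ^2$, with a finite spin space, range one and rates in $\{0,1\}$, which has the following property. For some configuration $\eta^*$ and some times $s_k\to\infty$, the laws $\delta_{\eta^*}P_{s_k}$ converge to a measure that is not stationary.
\end{proposition}

\begin{remark}
Running independent copies in parallel planes gives the same conclusion on $\ZZ^d$ for every $d\ge2$. Thus the attractor property holds for all finite range systems on $\ZZ^d$ with bounded rates if and only if $d=1$.
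\end{remark}

\appendix
\section{The Median of a Log-Concave Sample}

The following elementary estimate was used to prove \eqref{eq:timer}.

\begin{lemma}\label{lem:median}
There is a universal constant $C_4$ with the following property. Let $b\ge7$ be odd, and let $M$ be the median of $b$ independent copies of a random variable $Y$ with a log-concave density. Then $M$ has a log-concave density, and $\Var M\le C_4b^{-1}\Var Y$.
\end{lemma}

\begin{proof}
Let $f$ and $F$ be the density and distribution function of $Y$, and let $s^2=\Var Y$. Both $F$ and $1-F$ are log-concave \cite{Pre73}. Hence so is the density of $M$, which is proportional to $f\,F^{(b-1)/2}(1-F)^{(b-1)/2}$.

The function $\phi(p)=f(F^{-1}(p))$ is concave on $(0,1)$, because its derivative $(\log f)'(F^{-1}(p))$ is nonincreasing. Being nonnegative, it satisfies $\phi(p)\ge\min(p,1-p)\sup f$. Among densities with a given supremum the uniform one has the least variance, so $\sup f\ge1/(\sqrt{12}\,s)$. Integrating $(F^{-1})'=1/\phi$ and writing $z=|2p-1|$, we obtain
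\[
 \big|F^{-1}(p)-F^{-1}(\tfrac12)\big|\le\sqrt{12}\,s\,\log\frac1{1-z}\le\sqrt{12}\,s\,\frac{2z}{1-z^2}.
\]
Now $M$ has the law of $F^{-1}(U)$, where $U$ is the median of $b$ independent uniform variables. The density of $|2U-1|$ is at most $C\sqrt b\,(1-z^2)^{(b-1)/2}$, with $C$ universal. Therefore
\[
 \Var M\le Cs^2\sqrt b\int_0^1z^2(1-z^2)^{(b-5)/2}\,dz\le Cs^2\sqrt b\int_0^\infty z^2e^{-(b-5)z^2/2}\,dz\le\frac{C_4s^2}b .\qedhere
\]
\end{proof}

\end{document}
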